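\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\sX}{\mathsf X}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\fB}{\mathfrak B}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Effective Dynamics and Friction\\ of a Tracer Particle in an Ideal Bose Gas\\ at Fixed Density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a quantum particle coupled by a repulsive pair potential to an infinitely extended, three-dimensional ideal Bose gas at zero temperature. The mass of the particle, the potential and the density $\rho$ are fixed. None of them has to be small or large; only a countable set of densities is excluded. For states of low energy and slowly varying external potentials, we prove that the Schr\"odinger dynamics converges to a classical equation of motion with a retarded friction force. This equation depends on the microscopic model only through $\rho E'(\rho)^2$, where $E(\rho)$ is the ground state energy of the particle in the gas. We then show that a weak constant force $f$ produces the asymptotic mean velocity $v$ given by the drag law $f=\frac1{8\pi}\rho E'(\rho)^2|v|v$.
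\end{abstract}

\section{Introduction}

A tracer particle of mass $M$ in an ideal gas of $N$ bosons has the Hamiltonian
\begin{equation}\label{HN}
H_N:=\frac{p^2}{2M}-\sum_{k=1}^N\Delta_{y_k}+\sum_{k=1}^NW(x-y_k),\qquad p:=-i\nabla_x .
\end{equation}
Let the gas be condensed, and let $N\to\infty$ at fixed density $\rho$. The tracer particle and the excitations of the condensate are then governed by
\begin{equation}\label{H}
H:=\frac{p^2}{2M}+\int\nabla b_y^*\cdot\nabla b_y\,dy+\int W(x-y)\,a_y^*a_y\,dy,\qquad a_y:=b_y+\sqrt\rho ,
\end{equation}
on $\mathcal H:=L^2(\RR^3)\otimes\mathcal F$; see Appendix \ref{app:td}. Here $\mathcal F$ is the bosonic Fock space over $L^2(\RR^3)$, with creation and annihilation operators $b^*_y,b_y$. We set
\[
E(\rho):=\inf\operatorname{spec}H,\qquad s:=\sqrt\rho\,E'(\rho).
\]
The particle is driven by an external potential that varies on a large length scale $\lambda$:
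\begin{equation}\label{micro}
i\partial_t\Psi=\Big(H+\lambda^{-1}V\big(t/\lambda^2,x/\lambda\big)\Big)\Psi .
\end{equation}
We call (\ref{micro}) the \emph{microscopic dynamics}. The only limit to be taken is $\lambda\to\infty$, and the operator $H$ does not depend on $\lambda$.

The following picture suggests what the limit is. If the condensate amplitude near the particle changes from $\sqrt\rho$ to $\sqrt\rho+\zeta$, the ground state energy changes by $2s\Re\zeta$ to first order. From far away, the particle therefore looks like a point source of strength $s$, and it carries the cloud $b_y\approx-s/(4\pi|y-x|)$. This cloud has of order $\lambda$ excitations within distance $\lambda$. It should thus behave classically and dominate the inertia of the particle. In terms of $\tau=t/\lambda^2$, $X=x/\lambda$ and $\beta(Y)=\lambda b_{\lambda Y}$, one is led to the \emph{macroscopic dynamics}
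\begin{align}
i\partial_\tau\beta_\tau&=-\Delta\beta_\tau+s\,\delta_{X_\tau},\label{gas}\\
0&=-\nabla V(\tau,X_\tau)-2s\Re\nabla\beta_\tau(X_\tau).\label{tracer}
\end{align}
The field $\beta_\tau$ is singular at $X_\tau$, and Definition \ref{def:sol} gives the meaning of (\ref{tracer}).

The field can be eliminated. For a particle that has been at rest until time $0$, the result is
\begin{equation}\label{closed}
c_s\,\frac d{d\tau}\int_0^\tau\frac{\dot X_\sigma}{\sqrt{\tau-\sigma}}\,d\sigma+D[X](\tau)=-\nabla V(\tau,X_\tau),\qquad c_s:=\frac{s^2}{3(2\pi)^{3/2}},
\end{equation}
where, with $X_\sigma:=X_0$ for $\sigma<0$,
\begin{equation}\label{D}
D[X](\tau):=\frac{s^2}{(4\pi)^{3/2}}\int_0^\infty\frac{X_\tau-X_{\tau-t}}{t^{5/2}}\left[\cos\Big(\frac{|X_\tau-X_{\tau-t}|^2}{4t}-\frac{3\pi}4\Big)+\frac1{\sqrt2}\right]dt .
\end{equation}
The mass $M$ has disappeared from the inertial term. The term $D[X]$ describes friction by emission of \v Cerenkov radiation. The purpose of this paper is to derive these equations from (\ref{micro}), and to show that under a weak constant force $f$ the mean velocity approaches the value $v$ given by
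\begin{equation}\label{drag}
f=\frac{\rho E'(\rho)^2}{8\pi}\,|v|\,v .
\end{equation}

\begin{rem}
Write $E'(\rho)=4\pi a_{\rm eff}$ and recall that the bosons have mass $m=1/2$. Then (\ref{drag}) reads $f=4\pi a_{\rm eff}^2\,m\rho|v|v$. For an infinitely heavy particle, with $a_{\rm eff}$ replaced by the scattering length, this is the ideal gas case of a formula of Astrakharchik and Pitaevskii \cite{AP}. Our result says that the formula stays exact at finite mass and arbitrary coupling, although recoil then correlates the bosons. All these correlations are accounted for by $E'(\rho)$.
\end{rem}

Deckert, Fr\"ohlich, Pickl and Pizzo \cite{DFPP} derived a classical dynamics from (\ref{HN}) in the mean-field limit $M=\rho\to\infty$, for times of order one. Their motivation was friction by \v Cerenkov radiation, which has been analyzed for classical equations of this type in \cite{FGS1,FGS2,FG}. Later derivations treat interacting gases and lead to the Bogoliubov--Fr\"ohlich Hamiltonian \cite{LP,LT}, most recently in large volumes \cite{LPS}. In all these derivations, the parameters of the gas or its coupling to the particle are sent to a limit. A drift under a constant force was established in \cite{DFS} for a lattice particle weakly coupled to thermal reservoirs.

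Slowly varying potentials at fixed coupling have been studied for dressed electrons \cite{TS,BCFFS}. There the effective dynamics takes place on a mass shell and has no friction. In the ideal Bose gas one does not expect a quasi-particle of this kind \cite{GSBGM}, and radiation matters at leading order. We know of no earlier derivation of an equation of motion, or of a drag law, for (\ref{H}) with $\rho$, $M$ and $W$ all fixed.

Our proof uses no spectral information about $H$ other than its ground state energy. Several of its tools are standard: a concavity argument in the style of Griffiths \cite{Gri}, positivity in Fock space \cite{Gro}, and geometric localization \cite{DG}. The use of a superposition principle to identify a classical limit follows Ammari and Nier \cite{AN}. The main new estimates are those of Lemma \ref{lem:low}, which describe the cloud and its momentum in every state of low energy, and the dissipation inequality in Section \ref{sec:drag}.

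\section{Notation}

\begin{enumerate}
\item Scalar products are antilinear in the first argument. We write $\av A$ for the expectation of $A$ in a unit vector $\Psi$. For an operator, $\Re A:=(A+A^*)/2$ and $\Im A:=(A-A^*)/2i$.
\item $\cS$ is the Schwartz space on $\RR^3$, $\dot H^1:=\{\eta\in L^6:\nabla\eta\in L^2\}$, and $\widehat f(k):=\int e^{-ik\cdot y}f(y)\,dy$.
\item $G(y):=(4\pi|y|)^{-1}$ and $G_X:=G(\cdot-X)$. We sometimes allow $X=\infty$. In that case $G_X$, $\delta_X$ and the value at $X$ of a function vanishing at infinity are all zero.
\item We fix a radial function $0\le\vartheta\in C_c^\infty$ with support in the unit ball and integral $1$. We set $\vartheta^{(r)}:=r^{-3}\vartheta(\cdot/r)$ and $\gamma_K:=\vartheta^{(1/K)}*\vartheta^{(1/K)}$ for $K\in\mathbb N$.
\item $b(f):=\int\overline{f(y)}\,b_y\,dy$ and $\phi(f):=b(f)+b^*(f)$. Second quantization is denoted by $\dG$. For $r\ge1$,
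\[
f_r:=r^{-2}f(\cdot/r),\qquad f_{r,x}:=f_r(\cdot-x).
\]
\item The excess energy and the macroscopic observables are
\[
L:=H-E(\rho),\qquad h:=\lambda L,\qquad\sX:=x/\lambda,\qquad\Phi(f):=\phi(f_\lambda).
\]
Thus $\Phi(f)$ is the quantum counterpart of $2\Re\av{f,\beta}$.
\item Constants $C$ may depend on $\rho,M,W,V$, on the initial data and on a fixed final time, but never on $\lambda$ or $r$.
\end{enumerate}

\section{Main Results}

We assume that $M>0$, and that $W\in C_c^\infty(\RR^3)$ is non-negative and not identically zero. We choose the unit of length so that $W$ is supported in the unit ball. The potential $V\in C^\infty([0,\infty)\times\RR^3,\RR)$ is assumed to vanish outside a fixed ball of $\RR^3$.

Let $H_0:=p^2/2M+\dG(-\Delta)$, and let $\mathcal C$ be the space of vectors with finitely many non-zero Fock components, all of them Schwartz functions. By Hardy's inequality, $U:=\dG(W(x-\cdot))$ satisfies, on $\mathcal C$,
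\[
0\le U\le CH_0,\qquad H_0U+UH_0\ge-\big(1+\tfrac1{2M}\big)\dG\big(\Delta W(x-\cdot)\big)\ge-CH_0 .
\]
The terms of $H$ that are linear in $b,b^*$ are $H_0^{1/2}$-bounded. Hence $H$ is essentially self-adjoint on $\mathcal C$, has the same form domain as $H_0$, and $D(H)\subset D(H_0)$. Commutators are understood as forms on $D(H)$. We compute them on $\mathcal C$ and extend by continuity.

\begin{lem}\label{lem:E}
The function $E$ is differentiable at all $\rho>0$ outside a countable set. Where it is differentiable,
\[
0<4\pi a\le E'(\rho)\le\|W\|_1,\qquad 4\pi a:=\inf_{u\in\dot H^1}\Big(\|\nabla u\|_2^2+\int W|1+u|^2\Big).
\]
\end{lem}

From now on $\rho$ is any point at which $E$ is differentiable. In particular $s>0$.

\begin{defn}\label{def:init}
Let $X_0\in\RR^3$, $\eta_0\in\cS$ and $\beta_0:=\eta_0-sG_{X_0}$. A family of unit vectors $\Psi_0^\lambda\in\mathcal H$ is \emph{admissible} with data $(X_0,\eta_0)$ if, as $\lambda\to\infty$,
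\begin{enumerate}[label=(\alph*)]
\item $\av H\le E(\rho)+C/\lambda$,
\item $\av{\min\{1,|\sX-X_0|\}}\to0$,
\item $\av{|\Phi(f)-2\Re\av{f,\beta_0}|}\to0$ for every $f\in\cS$.
\end{enumerate}
We write $\av\cdot_\tau$ for expectations in the solution of (\ref{micro}) with initial value $\Psi_0^\lambda$, taken at time $t=\lambda^2\tau$.
\end{defn}

\begin{rem}\label{rem:init}
Admissible families exist for all data. If $\av H=E(\rho)+o(1/\lambda)$ and (b) holds, then (c) holds automatically with $\eta_0=0$. Both facts are proved in Step 1 of the proof of Theorem \ref{thm:main}. So every sufficiently accurate, macroscopically localized approximate ground state is admissible, with no assumption on its structure.
\end{rem}

\begin{defn}\label{def:sol}
A \emph{solution of the macroscopic dynamics} on $[0,T]$ with data $(X_0,\eta_0)$ is a continuous path $X:[0,T]\to\RR^3$ starting at $X_0$, together with
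\begin{equation}\label{duhamel}
\beta_\tau:=e^{i\tau\Delta}\beta_0-is\int_0^\tau e^{i(\tau-\sigma)\Delta}\delta_{X_\sigma}\,d\sigma ,
\end{equation}
such that $\eta_\tau:=\beta_\tau+sG_{X_\tau}$ is bounded in $\dot H^1$ and, for every $\tau\in[0,T]$,
\begin{equation}\label{balance}
\lim_{K\to\infty}\int_0^\tau\Big(\nabla V(\sigma,X_\sigma)+2s\Re(\nabla\gamma_K*\beta_\sigma)(X_\sigma)\Big)d\sigma=0 .
\end{equation}
\end{defn}

\begin{thm}\label{thm:main}
Let $X_0\in\RR^3$ and $\eta_0\in\cS$.
\begin{enumerate}[label=(\roman*)]
\item The macroscopic dynamics has a unique global solution. The path $X$ is $C^1$ and solves (\ref{closed}), with the additional force $-2s\Re(\nabla e^{i\tau\Delta}\eta_0)(X_\tau)$ on the right-hand side.
\item For every admissible family, every $T>0$ and every $f\in\cS$,
\[
\lim_{\lambda\to\infty}\ \sup_{0\le\tau\le T}\Big(\av{\min\{1,|\sX-X_\tau|\}}_\tau+\av{|\Phi(f)-2\Re\av{f,\beta_\tau}|}_\tau\Big)=0 .
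\]
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:drag}
Let $X_0=0$, $\eta_0=0$ and $F\in\RR^3\setminus\{0\}$. Define $v_F\in\RR^3$ by $F=\frac{s^2}{8\pi}|v_F|v_F$.
\begin{enumerate}[label=(\roman*)]
\item The macroscopic dynamics with $V(Y)=-F\cdot Y$ has a unique global solution. It satisfies $|X_\tau|<C_F(1+\tau)$ for some constant $C_F$, and $X_\tau/\tau\to v_F$ as $\tau\to\infty$.
\item For each $T$, let the potential in (\ref{micro}) be time-independent and equal to $-F\cdot Y$ for $|Y|\le C_F(1+T)$. Then every admissible family satisfies
\[
\lim_{T\to\infty}\lim_{\lambda\to\infty}\av{\min\{1,|\sX/T-v_F|\}}_T=0 .
\]
\end{enumerate}
\end{thm}

In microscopic units the force is $f=F/\lambda^2$ and the velocity is $v=v_F/\lambda$, which gives (\ref{drag}). The response to a weak force is thus proportional to $|f|^{1/2}$.

\begin{rem}
The theorems give no rate of convergence. They say nothing about densities at which $E$ has a kink, if there are any. Condition (a) requires the particle to be dressed initially. It excludes the product states of \cite{DFPP}, whose excess energy is of order one at fixed density.
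\end{rem}

\section{Proof of Main Theorem}

The proof has two parts. First we show that, on states with $\av h\le C$, the macroscopic observables commute as $\lambda\to\infty$, and that their limits satisfy classical constraints. Then we show that their joint distribution is transported along solutions of (\ref{gas})--(\ref{tracer}).

Two quantities cannot be followed directly. The macroscopic velocity $\lambda p/M$ has divergent fluctuations, so we recover the position from the singularity of the field. The force exerted by the gas also has divergent fluctuations on the macroscopic scale. We replace it by the time derivative of the following momentum, which will turn out to be small.

\begin{defn}
With $k=-i\nabla_y$, let
\[
\Pi^K:=p+\dG\big(k\,(1-\widehat\gamma_K(\lambda k))\big),\qquad B^K:=\int(\nabla\gamma_K)(\sX-Y)\,\lambda b_{\lambda Y}\,dY,\qquad R:=(1+h)^{-1}.
\]
Fix a sequence $\lambda\to\infty$. For sequences of operators, write $A\approx A'$ if $\|A-A'\|\to0$. The bounded sequences modulo $\approx$ form a $C^*$-algebra. Let $\fB$ be its unital $C^*$-subalgebra generated by
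\[
R,\qquad u(\sX)\ \ (u\in C_0(\RR^3)),\qquad R\Phi(f)R\ \ (f\in\cS),\qquad R\Pi^K_jR\ \ (K\in\mathbb N,\ j=1,2,3).
\]
\end{defn}

The operator $\Pi^K$ is the momentum of the particle together with all excitations of wavelength below about $\lambda/K$. For fixed $\lambda$ it is $H_0$-bounded.

\begin{lem}\label{lem:alg}
The generators are bounded sequences, and $\fB$ is separable and commutative. Hence $\fB=C(\Sigma)$ for a compact metrizable space $\Sigma$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item $\|\Phi(f)R^{1/2}\|$ is bounded and $\Phi(f)R^2\approx R\Phi(f)R$.
\item Each point of $\Sigma_0:=\{R>0\}\subset\Sigma$ determines $e\ge0$, $X\in\RR^3\cup\{\infty\}$, $\beta\in\cS'$ and $\pi^K\in\RR^3$ such that the generators take the values $(1+e)^{-1}$, $u(X)$, $2R^2\Re\av{f,\beta}$ and $R^2\pi^K_j$ there.
\item At every point of $\Sigma_0$ one has $\eta:=\beta+sG_X\in\dot H^1$ and, with $C$ independent of $K$,
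\begin{equation}\label{constraints}
\|\nabla\eta\|_2^2\le e,\qquad|\pi^K|\le CK^{-1/8}(1+e).
\end{equation}
\end{enumerate}
\end{lem}

Since $s>0$ and $G_X-G_{X'}\notin\dot H^1$ for $X\ne X'$, part (iii) shows that \emph{$\beta$ determines $X$}. The next lemma identifies the time derivatives.

\begin{lem}\label{lem:der}
The following sequences are bounded, and
\begin{align}
R\,i\lambda[h,\Phi(f)]\,R&\approx R\big(\Phi(-i\Delta f)-2s\Im f(\sX)\big)R,\label{der1}\\
R\,i\lambda[h,\Pi^K]\,R&\approx-2s\,R\,(\Re B^K)\,R.\label{der2}
\end{align}
For $u\in C_c^\infty$, the components of $u(\sX)R(\Re B^K)R$ belong to $\fB$. Their values on $\Sigma_0$ are those of $u(X)R^2\Re(\nabla\gamma_K*\beta)(X)$.
\end{lem}

We also use the following \emph{superposition principle} \cite[Theorem 7.1]{AT}. Let $c=(c_j)$ be a Borel vector field on $[0,T]\times\RR^{\mathbb N}$ with each $c_j$ bounded. Let $\nu_\tau$ be a weakly continuous family of probability measures on $\RR^{\mathbb N}$ such that
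\begin{equation}\label{cont}
\int P\,d\nu_\tau-\int P\,d\nu_0=\int_0^\tau\!\!\int\sum_jc_j(\sigma,q)\,\partial_jP(q)\,d\nu_\sigma(q)\,d\sigma
\end{equation}
for all bounded $C^1$ functions $P$ of finitely many coordinates with bounded gradient. Then there is a probability measure on continuous paths, with marginals $\nu_\tau$, that is concentrated on coordinatewise absolutely continuous solutions of $\dot q=c(\tau,q)$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
\textsc{Step 1: Limits of states.} Consider unit vectors with $\av h\le C$. Since $\fB$ is separable, along a subsequence they converge, as states on $\fB$, to a probability measure $\mu$ on $\Sigma$. Testing with continuous functions of $R$ gives $\mu(\Sigma_0)=1$ and $\int e\,d\mu\le\liminf\av h$. We claim that, for $m\in\RR$,
\begin{equation}\label{equiv}
\av{|\Phi(f)-m|}\to0\quad\Longleftrightarrow\quad2\Re\av{f,\beta}=m\ \ \mu\text{-a.s.}
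\end{equation}
Let $\chi\in C_c([0,\infty),\RR)$. By Lemma \ref{lem:alg}(i), $A:=(\Phi(f)-m)\chi(h)$ belongs to $\fB$, with value $(2\Re\av{f,\beta}-m)\chi(e)$. If this value vanishes a.s., then $\|A\Psi\|\to0$. We can choose $\chi$ so that $\chi(h)\Psi$ is uniformly as close to $\Psi$ as we like. Hence $\Phi(f)\to m$ in probability, and also in mean, because the second moments are bounded. The converse follows from the Cauchy--Schwarz estimate
\[
|\av{A^2}|=|\av{\Psi,(\Phi(f)-m)\chi(h)A\Psi}|\le C\av{|\Phi(f)-m|}^{1/2}.
\]

We can now justify Remark \ref{rem:init}. If $\av h\to0$ and (b) holds, then $e=0$ and $X=X_0$ a.s.\ for every limit $\mu$. So $\beta=-sG_{X_0}$ by (\ref{constraints}), and (c) follows from (\ref{equiv}). To construct such vectors, start from a state with $\av L\le\lambda^{-2}$ and apply the IMS localization formula in $x$ on the scale $\lambda^{3/4}$. One of the normalized pieces has $\av L\le C\lambda^{-3/2}$, and we translate it to $\lambda X_0$. General $\eta_0$ are obtained by the Weyl shift $b_y\mapsto b_y+\lambda^{-1}\eta_0(y/\lambda)$. This shift preserves (a), by (\ref{weyl}) below and Lemma \ref{lem:alg}(i).

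\medskip\noindent\textsc{Step 2: Bounded coordinates.} Fix $T$, an admissible family and a sequence $\lambda\to\infty$. Up to a phase, the generator of the evolution in $\tau$ is $\lambda(h+V)$, where $V=V(\tau,\sX)$. Thus $\frac d{d\tau}\av{h+V}_\tau=\av{\partial_\tau V}_\tau$, and $\av h_\tau\le C$ on $[0,T]$.

Set $c_0:=1+\sup|V|$, with the supremum over $[0,T]\times\RR^3$, and $R_\tau:=(h+V+c_0)^{-1}$. Then $R_\tau=Z_\tau R=RZ_\tau^*$, where
\[
Z_\tau=1-R_\tau(V+c_0-1)=\big(1+R(V+c_0-1)\big)^{-1}\in\fB .
\]
Choose a dense sequence $(f_n)$ in $\cS$, and enumerate the operators
\[
R_\tau,\qquad R_\tau\Phi(f_n)R_\tau,\qquad R_\tau\Pi^K_jR_\tau
\]
as $\mathsf q_1(\tau)=R_\tau,\mathsf q_2(\tau),\dots$ They belong to $\fB$. Their values $q=(q_j)$ on $\Sigma_0$ determine $\beta$ and $\pi^K$, hence $X$ and $e$. The set of all triples $(\tau,q,X)$ arising from $[0,T]\times\Sigma_0$ is $\sigma$-compact, so $X$ is a Borel function of $(\tau,q)$. These statements remain true, except for $\pi^K$, if the coordinates containing $\Pi^K$ are omitted.

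Let $\cD A:=\partial_\tau A+i\lambda[h+V,A]$ be the Heisenberg derivative. We have
\[
\cD R_\tau=-R_\tau(\partial_\tau V)R_\tau,\qquad[V,\Phi(f)]=0,\qquad i\lambda[V,\Pi^K]=-\nabla V(\tau,\sX).
\]
By Lemma \ref{lem:der}, each $\cD\mathsf q_j$ is bounded uniformly in $\lambda$ and $\tau$. Define $c_j(\tau,q)$ to be the time derivative of $q_j$ that the chain rule gives from
\begin{equation}\label{odes}
\begin{gathered}
\tfrac d{d\tau}\big(e+V(\tau,X)\big)=\partial_\tau V(\tau,X),\qquad i\dot\beta=-\Delta\beta+s\delta_X,\\
\dot\pi^K=-\nabla V(\tau,X)-2s\Re(\nabla\gamma_K*\beta)(X).
\end{gathered}
\end{equation}
Set $c_j=0$ at points that do not arise from $\Sigma_0$. If $\mathsf q_j$ does not contain $\Pi^K$, then $\cD\mathsf q_j\in\fB$, with value $c_j$ on $\Sigma_0$. Otherwise $u(\sX)\cD\mathsf q_j\in\fB$ for $u\in C_c^\infty$, with value $u(X)c_j$; in this case we put $c_j=0$ where $X=\infty$. Each $c_j$ is bounded.

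\medskip\noindent\textsc{Step 3: The continuity equation.} For a polynomial $P$, with any ordering of the factors, the Leibniz rule shows that $\tau\mapsto\av{P(\mathsf q(\tau))}_\tau$ is uniformly Lipschitz. Along a subsequence, all these functions converge uniformly. Their limits are the moments of a weakly continuous family of probability measures $\nu_\tau$ on a product of compact intervals. By Step 1, each $\nu_\tau$ is the image of a measure on $\Sigma_0$. Under $\nu_0$ we have $X=X_0$ and $\beta=\beta_0$ a.s.

Along a further subsequence, the functionals $A\mapsto\int_0^T\av{A(\tau)}_\tau d\tau$ on $C([0,T],\fB)$ converge to a measure $d\tau\,d\mu_\tau$ on $[0,T]\times\Sigma_0$. For a.e.\ $\tau$, the image of $\mu_\tau$ is $\nu_\tau$.

First omit the coordinates containing $\Pi^K$. Passing to the limit in the integrated Leibniz rule gives (\ref{cont}) for polynomials, and hence for $C^1$ functions. Apply the superposition principle. Almost every path arises from $\Sigma_0$ at time $0$ and at almost every later time. Since $\dot q_1=-q_1^2\partial_\tau V$, the coordinate $q_1$ stays positive. Dividing the other coordinates by $q_1^2$, we find that the path solves the first two equations in (\ref{odes}). So $e$ is bounded along the path, and by (\ref{constraints}) so is $\|\nabla\eta\|_2$. Lemma \ref{lem:holder} shows that $X$ is finite and H\"older continuous, after modification on a null set of times. In particular $\mu_\tau(X=\infty)=0$ for a.e.\ $\tau$.

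Now include all coordinates. Insert $1=u(\sX)+(1-u(\sX))$ in front of each $\cD\mathsf q_j$ in the Leibniz rule. Since $\fB$ is commutative, the second term contributes at most $C\int_0^T\av{(1-u(\sX))^2}_\tau^{1/2}d\tau+o(1)$. By what we have just shown, this vanishes as $\lambda\to\infty$ and then $u\uparrow1$. Thus (\ref{cont}) holds for all coordinates.

Apply the superposition principle again. Almost every path now solves all of (\ref{odes}). By (\ref{constraints}) and the continuity of $\pi^K$ in time, $\pi^K\to0$ uniformly along the path as $K\to\infty$. This is (\ref{balance}). So almost every path is a solution in the sense of Definition \ref{def:sol}.

\medskip\noindent\textsc{Step 4: Conclusion.} Solutions therefore exist on every interval $[0,T]$. Lemma \ref{lem:unique} gives uniqueness and the remaining assertions of (i).

Suppose that (ii) fails along sequences $\lambda_n\to\infty$ and $\tau_n\to\tau$. Carry out Steps 2 and 3 for $(\lambda_n)$, and let $\mu$ be a limit of the states at the times $\tau_n$. The moments converge uniformly in time, so the image of $\mu$ is $\nu_\tau$. By uniqueness, $\beta=\beta_\tau$ holds $\mu$-a.s., and hence also $X=X_\tau$. In view of (\ref{equiv}), this is a contradiction.
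\end{proof}

The proof has a further consequence. If $\eta_0=0$, we may take initial states with $\av h\to0$. For time-independent $V$, (\ref{constraints}) and (\ref{odes}) then give
\begin{equation}\label{energy}
\|\nabla\eta_\tau\|_2^2\le V(X_0)-V(X_\tau)
\end{equation}
for a.e.\ $\tau$, and for all $\tau$ by lower semicontinuity.

\medskip
It remains to prove Lemmas \ref{lem:E}, \ref{lem:alg} and \ref{lem:der}. In each basic estimate we modify a given state and use that its energy cannot fall below the ground state energy. There are four such modifications.
\begin{itemize}
\item \emph{Changing the condensate.} Let $H(z)$ be (\ref{H}) with $\sqrt\rho$ replaced by $z\in\mathbb C$. By gauge invariance its ground state energy is $E(|z|^2)$. With $S:=\int W(x-y)a_y\,dy$,
\begin{equation}\label{shiftz}
H(\sqrt\rho+\zeta)=H+2\Re(\overline\zeta S)+|\zeta|^2\|W\|_1 .
\end{equation}
\item \emph{Shifting the field.} For $g\in H^1$, the Weyl shift $b_y\mapsto b_y+g(y)$ turns $L$ into
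\begin{equation}\label{weyl}
L+\phi(-\Delta g)+\|\nabla g\|_2^2+2\Re\int W(x-y)\overline{g(y)}a_y\,dy+\int W(x-y)|g(y)|^2dy\ \ge0 .
\end{equation}
By continuity, this form inequality holds for all $g\in\dot H^1$.
\item \emph{Removing excitations.} Let $\theta$ be real and smooth, with $\nabla\theta$ compactly supported, and let $\theta_x:=\theta(\cdot-x)$. Second quantization of $f\mapsto(f\cos\theta_x,f\sin\theta_x)$ defines an isometry $J:\mathcal H\to\mathcal H\otimes\mathcal F$. It satisfies
\begin{equation}\label{J}
(b_y\otimes1)J=J\cos\theta_x(y)\,b_y,\qquad J^*p^2J=p^2+\dG(|\nabla\theta_x|^2).
\end{equation}
There are no cross terms in the second identity, because the vector $(\cos\theta,\sin\theta)$ is orthogonal to its derivatives.
\item \emph{Removing phases.} We replace the Fock components $\Psi_n$ by $(-1)^n|\Psi_n|$. Since $W\ge0$, this does not increase the energy.
\end{itemize}

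\begin{proof}[\textbf{Proof of Lemma \ref{lem:E}}]
For real $z$, the function $E(z^2)-z^2\|W\|_1$ is an infimum of affine functions of $z$, and it is even. It is therefore concave, and non-increasing for $z\ge0$. This gives the differentiability and the upper bound.

The number $a$ is positive because $\int W|u|^2\le C\|\nabla u\|_2^2$. Applying its definition, for fixed $x$, to the $\mathcal F$-valued function $y\mapsto b_y\Psi(x)$ gives $H-p^2/2M\ge4\pi a\rho$. Use (\ref{J}) with constant $\cos\theta=t\in(0,1)$:
\[
E(t^2\rho)\le J^*\big(H(t\sqrt\rho)\otimes1\big)J=H-(1-t^2)\Big(H-\frac{p^2}{2M}\Big)\le H-(1-t^2)4\pi a\rho .
\]
Hence $E(\rho)-E(t^2\rho)\ge4\pi a(\rho-t^2\rho)$.
\end{proof}

The next lemma contains all the information we need about states of low energy. It does not involve $\lambda$. Let $Q_\kappa:=(1+\kappa L)^{-1}$ and
\begin{gather*}
\cN(r):=\int_{|y-x|<r}b_y^*b_y\,dy,\qquad\cT(r):=\int_{|y-x|>r}\nabla b_y^*\cdot\nabla b_y\,dy,\\
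\Pi(r):=p+\dG\big(k(1-\widehat\vartheta(rk)^2)\big).
\end{gather*}

\begin{lem}\label{lem:low}
Let $r\ge1$, and let $\Psi$ be a unit vector in the form domain of $H$.
\begin{enumerate}[label=(\roman*)]
\item $\varepsilon(\kappa):=\|Q_\kappa^{1/2}(S-s)Q_\kappa^{1/2}\|\to0$ as $\kappa\to\infty$.
\item For bounded real $u$,
\[
|\Re\av{u(x)p}|+\Big|\Im\Big\langle\int W(x-y)u(y)b_y\,dy\Big\rangle\Big|\le C\|u\|_\infty\av L^{1/2}.
\]
If $u$ also has compact support, then
\[
\Big|\Im\int\av{b_y\Psi,u(y-x)\nabla b_y\Psi}dy\Big|\le\av L^{1/2}\av{\dG(u(\cdot-x)^2)}^{1/2}.
\]
\item For $f\in\cS$,
\[
\|\phi(f_r)\Psi\|^2+\|\phi(f_{r,x})\Psi\|^2\le C_f\big(r\av L+r^{-1}+\iota\big),
\]
where $\iota=0$ if $f$ is purely imaginary and $\iota=1$ otherwise. The constant $C_f$ is invariant under translations of $f$ and is controlled by finitely many Schwartz seminorms.
\item $r^{-1}\av{\cN(r)}+r\av{\cT(r)}\le C(1+r\av L)$.
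\item $|\av{\Pi(r)}|\le C(d^{1/8}+d)$, where $d:=r\av L+r^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
By continuity we may assume $\Psi\in\mathcal C$ whenever this is convenient.

\medskip\noindent\textsc{Part (i):} By (\ref{shiftz}) and the differentiability of $E$ at $\rho$,
\[
L+2\Re\big(\overline\zeta(S-s)\big)\ge-|\zeta|\,\omega(|\zeta|),\qquad\text{where }\omega(\delta)\to0\text{ as }\delta\to0 .
\]
Taking $\zeta=\pm\delta$ and $\zeta=\pm i\delta$ gives $\varepsilon(\kappa)\le(\kappa\delta)^{-1}+\omega(\delta)$.

\medskip\noindent\textsc{Part (ii):} In the $n$-th sector, let $j_0:=\Im(\overline{\Psi_n}\nabla_x\Psi_n)$ and $j_l:=\Im(\overline{\Psi_n}\nabla_{y_l}\Psi_n)$. Let
\[
w_n:=\sqrt{n+1}\;\overline{\Psi_n(x,y_1,\dots,y_n)}\,\Psi_{n+1}(x,y_1,\dots,y_n,y).
\]
Removing the phases lowers the energy by exactly
\[
\sum_n\int\frac{|j_0|^2/2M+\sum_{l\ge1}|j_l|^2}{|\Psi_n|^2}+2\sqrt\rho\sum_n\int W(x-y)\big(|w_n|+\Re w_n\big).
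\]
So this quantity is at most $\av L$. The two bounds involving derivatives follow by Cauchy--Schwarz.

For the remaining bound, note that $\sum_n\int W|w_n|\le C(1+\av L)^{1/2}$. This suffices if $\av L\ge1$. If $\av L<1$, use $(\Im w)^2\le2|w|(|w|+\Re w)$ and Cauchy--Schwarz.

\medskip\noindent\textsc{Part (iii):} Insert $g=\pm\kappa\,(G*f)(\cdot/r)$ with $\kappa>0$ into (\ref{weyl}), so that $-\Delta g=\pm\kappa f_r$. Since $\int W(x-y)a_y^*a_y\,dy\le H$, we obtain
\[
|\av{\phi(f_r)}|\le\kappa^{-1}\av L+C_f\kappa r+C_f(1+\av L)^{1/2}.
\]
If $f$ is imaginary, part (ii) improves the last term to $C_f\av L^{1/2}$. Optimizing over $\kappa$ gives, for all unit vectors in the form domain,
\begin{equation}\label{first}
\av{\phi(f_r)}^2\le C_f(r\av L+\iota).
\end{equation}

To pass to the second moment, we localize the observable $\phi:=\phi(f_r)$. Let
\[
\chi(t):=(r/2\pi)^{1/4}e^{-rt^2/4},\qquad\Psi^m:=\chi(\phi-m)\Psi\quad(m\in\RR).
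\]
Since $\int\chi(t-m)\chi(t'-m)\,dm=e^{-r(t-t')^2/8}$, the spectral theorem gives
\[
\int|\Psi^m\rangle\langle\Psi^m|\,dm=\mathbb E\,|e^{i\xi\phi}\Psi\rangle\langle e^{i\xi\phi}\Psi| ,
\]
where $\xi$ is a centered Gaussian variable of variance $r/4$. The operator $e^{i\xi\phi}$ is the Weyl shift by $i\xi f_r$. The terms in (\ref{weyl}) that are linear in $\xi$ have mean zero, and the quadratic ones are at most $C_f\xi^2r^{-3}$. Hence
\[
\int\av{\Psi^m,L\Psi^m}dm\le\av L+C_fr^{-2}.
\]
A variance is at most the second moment about any point, so
\[
\|\phi\Psi^m\|^2\le\|(\phi-m)\Psi^m\|^2+\av{\Psi^m,\phi\Psi^m}^2/\|\Psi^m\|^2 .
\]
Integrate over $m$. The left-hand side gives $\|\phi\Psi\|^2$, and the first term on the right gives $1/r$. For the second term, apply (\ref{first}) to $\Psi^m/\|\Psi^m\|$. This proves the bound for $f_r$.

For $f_{r,x}$, localize $x$ to the balls $|x/r-n|<2$, $n\in\mathbb Z^3$. By the IMS formula this increases $\av L$ by at most $Cr^{-2}$ in total. For $x$ in such a ball and $\Xi\in\mathcal F$, Sobolev's inequality in the translation parameter gives
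\[
\|\phi(f_{r,x})\Xi\|^2\le C\sum_{|\alpha|\le2}\int_{|Y-n|<2}\big\|\phi\big((\partial^\alpha f(\cdot-Y))_r\big)\Xi\big\|^2dY .
\]
Apply the bound already proved to each localized piece of $\Psi$, and sum over $n$.

\medskip\noindent\textsc{Part (iv):} Let $\mathcal A(r):=\cN(4r)-\cN(2r)$. Take $\theta=0$ on $|y|\le2r$ and $\theta=\pi/2$ on $|y|\ge4r$, with $|\nabla\theta|\le C/r$. The interaction is unchanged by $J$. By (\ref{J}) and the IMS formula,
\[
0\le J^*(L\otimes1)J=L-\dG\big(\sin\theta_x(-\Delta)\sin\theta_x\big)+\big(1+\tfrac1{2M}\big)\dG(|\nabla\theta_x|^2).
\]
Therefore $\cT(4r)\le L+Cr^{-2}\mathcal A(r)$.

For $0<\delta\le1$, split $b=(b-\vartheta^{(\delta r)}*b)+\vartheta^{(\delta r)}*b$. The first part is controlled by the gradient of $b$. The second part, evaluated at $x+w$, equals $r^{-1}b(f_{r,x})$ with $f=\vartheta^{(\delta)}(w/r-\cdot)$. Since $2b(f)=\phi(f)+i\phi(if)$, part (iii) applies to it. We obtain
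\begin{equation}\label{annulus}
\mathcal A(r)\le2\delta^2r^2\cT(r)+C_\delta\,r(1+rL).
\end{equation}
For a small fixed $\delta$ it follows that
\[
\cT(4r)\le\tfrac18\cT(r)+C(L+r^{-1}).
\]
For $1\le r\le4$ we have $\cT(r)\le H=L+E(\rho)$. Induction gives $\cT(r)\le C(L+r^{-1})$ for all $r\ge1$. Then (\ref{annulus}) gives $\mathcal A(r)\le Cr(1+rL)$. Sum over dyadic annuli, and use Hardy's inequality $\cN(4)\le CH$ for the innermost ball.

\medskip\noindent\textsc{Part (v):} Work at fixed $x$ and integrate over $x$ at the end. Put
\[
u(y):=b_y\Psi(x),\qquad u_<:=\vartheta^{(r)}*u,\qquad u_>:=u-u_<,\qquad j[u]:=\Im\av{u,\nabla u}_{\mathcal F}.
\]
Let $A\ge2$. Let $0\le\psi\le1$ be a function of $y-x$ that equals $1$ for $|y-x|\le Ar$ and $0$ for $|y-x|\ge2Ar$, with $|\nabla\psi|\le C/(Ar)$. Then
\[
\av{\Pi(r)}=\av p+\int\psi\,j[u]-\int\psi\,j[u_<]+\int(1-\psi)\big(j[u]-j[u_<]\big).
\]
By (ii) and (iv), the first two terms are at most $CA(d^{1/2}+d)$ in modulus.

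For the third term, put $y=x+w$. After integration over $x$, the current $j[u_<]$ becomes $r^{-3}\Im\av{b(f_{r,x})\Psi,b(g_{r,x})\Psi}$, where $f=\vartheta(w/r-\cdot)$ and $g=(\nabla\vartheta)(w/r-\cdot)$ are real. For real test functions $f,g$ one has $[\phi(f),\phi(g)]=[\phi(if),\phi(ig)]=0$, and so
\[
4\Im\av{b(f)\Psi,b(g)\Psi}=\Re\av{\phi(f)\Psi,\phi(ig)\Psi}-\Re\av{\phi(if)\Psi,\phi(g)\Psi}.
\]
Each product contains one imaginary test function. By (iii), the third term is at most $CA^3d^{1/2}(1+d)^{1/2}$.

After an integration by parts, the fourth term equals
\[
\int(1-\psi)\Im\av{u_>,\nabla u+\nabla u_<}+\int\nabla\psi\,\Im\av{u_<,u_>}.
\]
On the region $|y-x|\ge Ar$, the $L^2$ norms of $u_>/r$, $\nabla u$ and $\nabla u_<$ are at most $\av{\cT(Ar/2)}^{1/2}$. On the support of $\nabla\psi$, the norm of $u_<$ is at most $\av{\cN(3Ar)}^{1/2}$. By (iv), the fourth term is at most $C(A^{-1}+d)$.

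Altogether $|\av{\Pi(r)}|\le CA^{-1}+CA^3(d^{1/2}+d)$. Choose $A=2+d^{-1/8}$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:alg}}]
Lemma \ref{lem:low}(iii) with $r=\lambda$ bounds $\Phi(f)R^{1/2}$, uniformly in $\lambda$ and continuously in $f\in\cS$. Next, $\Pi^K=\Pi(\lambda/K)$. For $\lambda\ge K^2$, Lemma \ref{lem:low}(v) gives
\begin{equation}\label{Pismall}
\pm\Pi^K_j\le CK^{-1/8}(1+h).
\end{equation}
So the generators are bounded and $\fB$ is separable.

Let $u$ be smooth and bounded, with bounded derivatives. For real $u$ we have $i[h,u(\sX)]=M^{-1}\Re(\nabla u(\sX)\cdot p)$. Lemma \ref{lem:low}(ii) thus gives
\begin{equation}\label{commX}
\|R^{1/2}[h,u(\sX)]R^{1/2}\|\le C\lambda^{-1/2}.
\end{equation}
The canonical commutation relations give
\begin{equation}\label{commb}
i\lambda[h,b(f_\lambda)]=-i\,b\big((-\Delta f)_\lambda\big)-i\int W(x-y)\overline{f(y/\lambda)}\,a_y\,dy .
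\end{equation}
The total momentum $p+\dG(k)$ commutes with $H$, and $\dG(k\widehat\gamma_K(\lambda k))$ commutes with $H_0$. Therefore
\begin{equation}\label{commPi}
i\lambda[h,\Pi^K]=-2\Re\int W(x-y)\,a_y^*\,B^K(y/\lambda)\,dy ,
\end{equation}
where $B^K(Y)$ is $B^K$ with $\sX$ replaced by $Y$. On the support of $W$ we have $|y/\lambda-\sX|\le1/\lambda$. By Lemma \ref{lem:low}(iii), the right-hand sides of (\ref{commb}) and (\ref{commPi}) are uniformly bounded after multiplication by $R^{1/2}$ on both sides.

Let $A,A'$ be any of the operators $u(\sX)$, $\Phi(f)$, $\Pi^K_j$. Their commutator is $\lambda^{-1}$ times a constant, a bounded function of $\sX$, or a multiple of some $\Phi(g)$. Hence
\[
\|R^{1/2}AR^{1/2}\|\le C,\qquad R^{1/2}[h,A]R^{1/2}\approx0,\qquad R^{1/2}[A,A']R^{1/2}\approx0 .
\]
From $[A,R]=R[h,A]R$ we get $AR^2\approx RAR\approx R^2A$, as well as $[R,RAR]\approx0$ and $[R,u(\sX)]\approx0$. It follows that
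\begin{gather*}
[RAR,RA'R]\approx R^2[A,A']R^2\approx0,\\
[u(\sX),RAR]=[u(\sX),R]AR+R[u(\sX),A]R+RA[u(\sX),R]\approx0 .
\end{gather*}
This proves commutativity and (i). Part (ii) follows from Gelfand's theorem and the continuity in $f$.

The second bound in (\ref{constraints}) follows on multiplying (\ref{Pismall}) by $R$ on both sides. For the first bound we need the relation
\begin{equation}\label{source}
R\int W(x-y)u(y/\lambda)a_y\,dy\;R\approx R\,u(\sX)S\,R\approx s\,R\,u(\sX)R .
\end{equation}
Its first step follows from $|u(y/\lambda)-u(\sX)|\le C/\lambda$ on the support of $W$. Its second step follows from (\ref{commX}) and Lemma \ref{lem:low}(i), since $R=Q_\lambda$.

Now let $f\in\cS$ and $u:=G*f$. Insert $g=-\lambda^{-1}u(\cdot/\lambda)$ into (\ref{weyl}) and multiply by $\lambda$:
\[
h-\Phi(f)+\|\nabla u\|_2^2-2\Re\int W(x-y)\overline{u(y/\lambda)}\,a_y\,dy\ge-C/\lambda .
\]
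Multiply by $R$ on both sides and use (\ref{source}). At every point of $\Sigma_0$ we obtain
\[
2\Re\av{f,\beta+sG_X}\le e+\|\nabla G*f\|_2^2\qquad\text{for all }f\in\cS .
\]
By duality, $\eta\in\dot H^1$ and $\|\nabla\eta\|_2^2\le e$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:der}}]
Boundedness was shown in the previous proof. Relation (\ref{der1}) follows from (\ref{commb}) and (\ref{source}).

Let $B$ be a component of $B^K$. It has the form $b(f_{\lambda,x})$ with $f\in\cS$. By Lemma \ref{lem:low}(iii), applied to the derivatives of $f$, we may replace $B^K(y/\lambda)$ by $B^K$ in (\ref{commPi}), with an error $O(1/\lambda)$. So (\ref{der2}) reduces to
\begin{equation}\label{SB}
R(S^*-s)BR\approx0 .
\end{equation}
To use Lemma \ref{lem:low}(i), we show that $B$ does not create an excess energy of order one. For fixed $\kappa\le\lambda$,
\[
(1-Q_\kappa)BR^2=\kappa Q_\kappa BLR^2+\kappa Q_\kappa[H,B]R^2 .
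\]
The first term is $O(\kappa/\lambda)$, because $BR$ is bounded and $\|LR\|\le1/\lambda$. In the second term, the field energy and the interaction contribute $O(\kappa/\lambda^2)$, as in (\ref{commb}). For the kinetic energy of the particle, write
\[
[p^2,B]=\sum_j\big(2p_j[p_j,B]-[p_j,[p_j,B]]\big).
\]
Each commutator with $p_j$ differentiates $f$ and gives a factor $1/\lambda$, and $Q_\kappa p_j$ is bounded. Hence $(1-Q_\kappa)BR^2\approx0$.

The operator $R(S^*-s)$ is uniformly bounded, and $\|R(S^*-s)Q_\kappa\|\le\varepsilon(\kappa)$. Therefore
\[
\limsup_{\lambda\to\infty}\|R(S^*-s)BR^2\|\le C\varepsilon(\kappa),
\]
and the right-hand side tends to zero as $\kappa\to\infty$. This proves (\ref{SB}) on the range of $\mathbf 1(h\le n)$, for each fixed $n$. On the complementary range the norm is $O(n^{-1/2})$, since $BR^{1/2}$ is bounded. So (\ref{SB}) holds.

For the last assertion, expand the smooth, compactly supported, $\cS$-valued function $Y\mapsto u(Y)\partial_j\gamma_K(Y-\cdot)$ in a Fourier series on a large cube, and multiply by a cutoff. This writes it as $\sum_nu_n(Y)g_n$, where the $u_n\in C_c^\infty$ are uniformly bounded and the $g_n$ decay rapidly in $\cS$. The corresponding operator series converges uniformly in $\lambda$, and each of its terms belongs to $\fB$.
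\end{proof}

\section{Proof of the Drag Law}\label{sec:drag}

The idea is to compare the energy and the momentum of the emitted radiation. For motion along a line with mean velocity $v$, we show that the energy is at least $v$ times the momentum, up to small errors. Near-equality forces the radiation to be distributed as for uniform motion. A constant force supplies energy and momentum in exactly the ratio $v$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:drag}}]
Cut off the potential $-F\cdot Y$ outside a large ball, and consider a time $T$ up to which the solution stays in that ball. Constants in this proof depend neither on $T$ nor on the ball. By uniqueness and rotation invariance, $X_\tau$ is parallel to $F$. We take $F$ along the positive first axis, and write $F$, $X_\tau$ and $q$ for the first components of $F$, $X_\tau$ and $k$. By (\ref{energy}), $v:=X_T/T\ge0$.

\medskip\noindent\textsc{Step 1: Energy.} Define
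\[
I_q(\omega):=\int_0^Te^{i\omega\sigma-iqX_\sigma}d\sigma,\qquad A_q(\omega):=I_q(\omega)+\frac{1-e^{i\omega T-iqX_T}}{i\omega}.
\]
Then (\ref{duhamel}) gives
\begin{equation}\label{fourier}
e^{ik^2T}\widehat\beta_T(k)=-sk^{-2}-isI_q(k^2),\qquad e^{ik^2T}\widehat\eta_T(k)=-isA_q(k^2).
\end{equation}
In the variables $q$ and $\omega=k^2$, the measure $dk$ becomes $\pi\,dq\,d\omega$ on $\{\omega>q^2\}$. Put $c:=s^2/4\pi$ and
\[
w(q):=\frac1{2\pi T}\int_{q^2}^\infty|A_q|^2d\omega,\qquad m(q):=\frac1{2\pi T}\int_{q^2}^\infty(\omega-q^2)|A_q|^2d\omega .
\]
The energy inequality (\ref{energy}) reads
\begin{equation}\label{en2}
c\int\big(m(q)+q^2w(q)\big)dq\le Fv .
\end{equation}

Extend $X$ by constants outside $[0,T]$. For $q\neq0$ let
\[
U(\sigma):=\exp\big(-iqX_\sigma-q^2\operatorname{dist}(\sigma,[0,T])\big),\qquad\widetilde U(\omega):=\int e^{i\omega\sigma}U(\sigma)\,d\sigma .
\]
Integrating the two tails explicitly gives $|\widetilde U-A_q|\le2q^2/\omega^2$. Plancherel's theorem gives
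\[
\frac1{2\pi}\int_\RR|\widetilde U|^2d\omega=T+q^{-2},\qquad\frac1{2\pi}\int_\RR\omega|\widetilde U|^2d\omega=qvT .
\]
Hence $\frac1{2\pi T}\int_{q^2}^\infty(\omega-q^2)|\widetilde U|^2d\omega\ge qv-q^2-1/T$. The triangle inequality in $L^2$ now yields
\begin{equation}\label{wm}
\sqrt{w(q)}\le1+\frac2{|q|\sqrt T},\qquad\sqrt{m(q)}\ge\sqrt{q(v-q)}-\frac2{\sqrt T}\quad\text{for }0<q<v ,
\end{equation}
where the first bound holds for all $q\ne0$.

In particular, (\ref{en2}) implies $c(v^3/12-4v/T)\le Fv$. So $X_T\le C(T+\sqrt T)$. The cutoff can therefore be removed, and the solution is global. From now on $T\ge1$, so that $v\le C$.

\medskip\noindent\textsc{Step 2: Momentum.} Equation (\ref{gas}) gives $\partial_\tau|\widehat\beta_\tau|^2=-2s\Im(e^{iqX_\tau}\widehat\beta_\tau)$. So (\ref{balance}) says that
\[
FT=\lim_{K\to\infty}(2\pi)^{-3}\int q\,\widehat\gamma_K(k)\big(|\widehat\beta_T|^2-s^2|k|^{-4}\big)dk .
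\]
Let $0<\delta<1$. By (\ref{fourier}), the bracket is bounded by $s^2(|I_q|^2+2|I_q|/\omega)$. Since $\int_\RR|I_q|^2d\omega=2\pi T$, the region $|q|\le\delta$ contributes $O(\delta^2T+\delta\sqrt T)$.

For $|q|>\delta$ we use that the bracket differs from $|\widehat\eta_T|^2$ by at most $2s|\widehat\eta_T|/k^2$. This difference contributes at most $C\delta^{-1/2}\|\nabla\eta_T\|_2\le C\sqrt{T/\delta}$. The same bounds justify dominated convergence as $K\to\infty$. Hence
\begin{equation}\label{mom2}
F=c\int_{|q|>\delta}q\,w(q)\,dq+O(\delta^2)+O_\delta(T^{-1/2}).
\end{equation}

\medskip\noindent\textsc{Step 3: Dissipation inequality.} Restrict the integral in (\ref{en2}) to $|q|>\delta$, and subtract $v$ times (\ref{mom2}):
\[
\int_{|q|>\delta}\big(m(q)-q(v-q)w(q)\big)dq\le C\delta^2+C_\delta T^{-1/2}.
\]
For $q\notin(0,v)$, the integrand is at least $|q||q-v|w(q)$. For $\delta<q<v$, (\ref{wm}) shows that it is at least $q(v-q)|1-w(q)|-C_\delta T^{-1/2}$. Therefore
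\[
\int_{|q|>\delta}|q|\,|q-v|\,\big|w(q)-\mathbf 1_{(0,v)}(q)\big|\,dq\le C\delta^2+C_\delta T^{-1/2}.
\]
We use this bound where $|q-v|>\delta$. Where $|q-v|\le\delta$, we use that $w\le9$ for $|q|>\delta$ and $T\ge\delta^{-2}$. We may then replace $w$ by $\mathbf 1_{(0,v)}$ in (\ref{mom2}), and obtain
\[
F=\tfrac c2v^2+O(\delta)+O_\delta(T^{-1/2}).
\]
Let $T\to\infty$ and then $\delta\to0$. Since $c/2=s^2/8\pi$, this proves (i). Part (ii) follows from (i) and Theorem \ref{thm:main}.
\end{proof}

\appendix

\section{Estimates for the Macroscopic Dynamics}

\begin{lem}\label{lem:holder}
Let $I\subset[0,T]$ have full measure and contain $0$. For $\tau\in I$, let $X_\tau\in\RR^3\cup\{\infty\}$ and $\beta_\tau=\eta_\tau-sG_{X_\tau}$, where $\eta_\tau$ is bounded in $\dot H^1$ and $X_0\ne\infty$. Suppose that (\ref{gas}) holds in $\cS'$, in integrated form between any two times in $I$. Then $X$ is finite on $I$, and
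\begin{equation}\label{holder}
|X_\tau-X_\sigma|\le C|\tau-\sigma|^{3/4}.
\end{equation}
The continuous extension of $(X,\beta)$ to $[0,T]$ satisfies (\ref{duhamel}) and the same bound on $\eta_\tau$.
\end{lem}

\begin{proof}
Equation (\ref{gas}) reads $i\partial_\tau\beta=-\Delta\eta$. Testing it with $-\Delta u$, where $u\in C_c^\infty$, gives
\[
s|u(X_\tau)-u(X_\sigma)|\le C\|\nabla u\|_2+C|\tau-\sigma|\,\|\nabla\Delta u\|_2 .
\]
Suppose that $X_\sigma$ is finite. Take $u=u_0((\cdot-X_\sigma)/\ell)$ with $\ell=|\tau-\sigma|^{1/2}$. The right-hand side is then at most $C\ell^{1/2}$.

First let $u_0$ be supported in the unit ball, with $u_0(0)=1$. This shows that $|X_\tau-X_\sigma|\le\ell$ whenever $\ell$ is below a fixed constant. Then let $u_0(y)=y_j$ on the unit ball. This gives $|X_\tau-X_\sigma|\le C\ell^{3/2}$. Starting from $\sigma=0$, finitely many such steps cover $I$. The last assertion follows from weak lower semicontinuity and Duhamel's formula in $\cS'$.
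\end{proof}

\begin{lem}\label{lem:unique}
For any smooth $V$ there is at most one solution in the sense of Definition \ref{def:sol}. It satisfies $X\in C^1([0,T])$ and
\begin{equation}\label{abel}
c_s\int_0^\tau\frac{\dot X_\sigma\,d\sigma}{\sqrt{\tau-\sigma}}=\int_0^\tau\mathcal K[X](\sigma)\,d\sigma ,
\end{equation}
where $\mathcal K[X](\sigma):=-\nabla V(\sigma,X_\sigma)-2s\Re(\nabla e^{i\sigma\Delta}\eta_0)(X_\sigma)-D[X](\sigma)$.
\end{lem}

\begin{proof}
Extend $X$ by constants outside $[0,T]$. Then (\ref{holder}) holds on $\RR$, and $\|X-X_{\cdot-t}\|_{L^2(\RR)}\le C|t|^{3/4}$. Let $\Gamma_t(y):=(4\pi it)^{-3/2}e^{i|y|^2/4t}$ be the kernel of $e^{it\Delta}$. In $\cS'$ one has $\int_0^\infty\Gamma_{\pm t}\,dt=\mp iG$. So (\ref{duhamel}) gives
\begin{align}
\beta_\tau&=e^{i\tau\Delta}\eta_0-is\int_0^\infty\Gamma_t(\cdot-X_{\tau-t})\,dt,\label{ret}\\
\xi:=e^{-iT\Delta}\eta_T-\eta_0&=-is\int_\RR e^{-i\sigma\Delta}\delta_{X_\sigma}d\sigma,\qquad\xi\in\dot H^1.\label{scat}
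\end{align}

\noindent\textsc{Step 1: $\dot X\in L^3$.} Choose a real $\psi\in C_c^\infty((\frac12,2))$ such that the dyadic dilates of $\omega^{3/2}\psi(\omega)$ form a partition of unity on $(0,\infty)$. The kernel of $\psi(-\Delta/\Omega)e^{it\Delta}$ has the form $\Omega^{3/2}\Theta(\Omega t,\Omega^{1/2}y)$, with $\Theta$ radial in $y$. By non-stationary phase, $\Theta(t,y)$ and all its $y$-derivatives are $O((1+|t|)^{-10})$ in the region $|y|\le(1+|t|)/2$. In this region,
\[
\nabla\Theta(t,y)=g(t)\,y+O\big(|y|^3(1+|t|)^{-10}\big),\qquad g(t)=-\frac1{12\pi^2}\int\omega^{3/2}\psi(\omega)e^{-i\omega t}d\omega .
\]
By (\ref{holder}), the points $(\Omega(\tau-\sigma),\Omega^{1/2}(X_\tau-X_\sigma))$ lie in this region when $\Omega$ is large.

Apply $\nabla\psi(-\Delta/\Omega)e^{i\tau\Delta}$ to (\ref{scat}) and evaluate at $X_\tau$. Since $\int g=0$, the function $P_\Omega X:=\Omega g(\Omega\,\cdot)*X$ satisfies
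\[
\Omega^{3/2}|P_\Omega X(\tau)|\le C\big|(\psi(-\Delta/\Omega)e^{i\tau\Delta}\nabla\xi)(X_\tau)\big|+C\Omega^{7/2}\int\frac{|X_\tau-X_{\tau-t}|^3}{(1+\Omega|t|)^{10}}\,dt .
\]
The last term is $O(\Omega^{1/4})$ in $L^2(d\tau)$, by the two bounds on the increments of $X$. For the first term, consider the map $f\mapsto(\psi(-\Delta/\Omega)e^{i\tau\Delta}f)(X_\tau)$ from $L^2(\RR^3)$ to $L^2(d\tau)$. Its product with its adjoint has a kernel bounded by $C\Omega^{3/2}(1+\Omega|\tau-\sigma|)^{-10}$, by the same non-stationary phase estimate. So the map has norm $O(\Omega^{1/4})$.

We conclude that $\|P_\Omega X\|_2\le C\Omega^{-5/4}$. Up to a constant, $P_\Omega X$ and its complex conjugate are the Littlewood--Paley pieces of the real function $X$. Bernstein's inequality gives $\|P_\Omega\dot X\|_3\le C\Omega^{-1/12}$. This is summable over large dyadic $\Omega$, and the low-frequency remainder is smooth. Hence $\dot X\in L^3$.

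\medskip\noindent\textsc{Step 2: The integral equation.} Let $\Gamma^K_t:=\gamma_K*\Gamma_t$, which is radial. Write
\[
\nabla\Gamma_t^K(y)=g_K(t)\,y+r_K(t,y),\qquad g_K(t):=\tfrac13\Delta\Gamma^K_t(0)=-\tfrac i3\partial_t\Gamma^K_t(0).
\]
By (\ref{ret}), the field emitted by the particle contributes to the integral in (\ref{balance}) the term
\begin{equation}\label{self}
2s^2\int_0^\tau\!\!\int_0^\infty\Im\nabla\Gamma_t^K(X_\sigma-X_{\sigma-t})\,dt\,d\sigma .
\end{equation}
Here $|X_\sigma-X_{\sigma-t}|\le C\sqrt t$. For $|y|\le C\sqrt t$ one has $|\partial^\alpha\Gamma^K_t(y)|\le C_\alpha t^{-(3+|\alpha|)/2}$, uniformly in $K$. To see this, rescale the Fourier integral to $t=1$ and integrate by parts for large $|k|$; the dilates of $\widehat\gamma_1$ satisfy uniform symbol estimates of order zero there.

Thus $|r_K(t,y)|\le C|y|^3t^{-7/2}$. Since $X$ is bounded and $\dot X\in L^3$,
\[
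\int_0^T\!\!\int_0^\infty|X_\sigma-X_{\sigma-t}|^3\,t^{-7/2}\,dt\,d\sigma<\infty .
\]
Moreover $r_K(t,y)\to r(t,y):=\frac{iy}{2t}(4\pi it)^{-3/2}(e^{i|y|^2/4t}-1)$. By dominated convergence, the contribution of $r_K$ to (\ref{self}) tends to $\int_0^\tau D[X]\,d\sigma$.

For the linear part, use $\int_0^\tau(X_\sigma-X_{\sigma-t})\,d\sigma=\int_0^\tau\min\{t,\tau-\sigma\}\dot X_\sigma\,d\sigma$. The contribution of $g_K$ is then $\int_0^\tau m_K(\tau-\sigma)\dot X_\sigma\,d\sigma$, where
\[
m_K(u):=2s^2\Im\int_0^\infty\min\{t,u\}g_K(t)\,dt=\frac{2s^2}3\Re\int_0^u\Gamma^K_t(0)\,dt=-\frac{2s^2}3\Re\int_u^\infty\Gamma^K_t(0)\,dt .
\]
The last step holds because $\int_0^\infty\Gamma_t^K(0)\,dt=-i(\gamma_K*G)(0)$ is imaginary. Hence $|m_K(u)|\le Cu^{-1/2}$ and $m_K(u)\to c_su^{-1/2}$. The smooth field $e^{i\tau\Delta}\eta_0$ passes to the limit directly. This proves (\ref{abel}).

\medskip\noindent\textsc{Step 3: Regularity and uniqueness.} Abel's inversion formula turns (\ref{abel}) into
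\begin{equation}\label{volterra}
\dot X_\tau=\frac1{\pi c_s}\int_0^\tau\frac{\mathcal K[X](\sigma)}{\sqrt{\tau-\sigma}}\,d\sigma .
\end{equation}
In $|r(t,y)|\le C|y|^3t^{-7/2}$, bound one factor $|y|$ by (\ref{holder}). Bound the other two by $t\,\mathcal M\dot X$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. This gives $|\mathcal K[X]|\le C+C(\mathcal M\dot X)^2$.

So $\mathcal K[X]\in L^{3/2}$, and the Hardy--Littlewood--Sobolev inequality gives $\dot X\in L^6$. Then $\mathcal K[X]\in L^3$, and (\ref{volterra}) shows that $\dot X$ is continuous.

Let $X$ and $\widetilde X$ be two solutions, and set $d(\tau):=\sup_{\sigma\le\tau}|\partial_\sigma(X_\sigma-\widetilde X_\sigma)|$. Since $|\nabla_yr(t,y)|\le C|y|^2t^{-7/2}$,
\[
|\mathcal K[X]-\mathcal K[\widetilde X]|(\sigma)\le C\,d(\sigma)\Big(1+\int_0^\infty\min\{t,T\}^3t^{-7/2}dt\Big)\le C\,d(\sigma).
\]
If $d(\tau_0)=0$, then (\ref{volterra}) gives $d(\tau)\le C\sqrt{\tau-\tau_0}\,d(\tau)$ for $\tau\ge\tau_0$. Since $d(0)=0$, it follows in finitely many steps that $d=0$ on $[0,T]$.
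\end{proof}

\section{The Thermodynamic Limit}\label{app:td}

Let $\varphi\in C_c^\infty(\RR^3,\RR)$ satisfy $\|\varphi\|_2=1$ and $\varphi=1$ near the origin. Put $\varphi_N:=\ell^{-3/2}\varphi(\cdot/\ell)$, where $N=\rho\ell^3$. A wave function of the tracer particle and $N$ bosons can be written uniquely as $\sum_{n\le N}\varphi_N^{\otimes(N-n)}\otimes_s\Psi_n$, with $\Psi_n$ orthogonal to $\varphi_N$ in each boson variable. The excitation map $U_N$ of \cite{LNSS} sends it to $(\Psi_n)_n\in\mathcal H$. This map is an isometry, and it commutes with the observables of the tracer particle.

\begin{lem}
Fix $\lambda$. Let $\Psi_N(t)$ evolve with $H_N-N\|\nabla\varphi_N\|_2^2+\lambda^{-1}V(t/\lambda^2,x/\lambda)$, and let $\Psi(t)$ solve (\ref{micro}). If $U_N\Psi_N(0)\to\Psi(0)$ as $N\to\infty$, then $U_N\Psi_N(t)\to\Psi(t)$ for every $t\ge0$. Every $\Psi(0)\in\mathcal H$ is such a limit.
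\end{lem}

\begin{proof}
Let $\mathcal C_0\subset\mathcal C$ consist of the vectors whose components have compact support and integral zero in each boson variable. Compactly supported smooth functions with integral zero are dense in $H^2(\RR^3)$, so $\mathcal C_0$ is a core for $H$. Each of its elements lies in the range of $U_N$ for large $N$. This proves the last assertion.

Let $q_N:=1-|\varphi_N\rangle\langle\varphi_N|$, $W_x:=W(x-\cdot)$ and $\mathsf n:=\dG(1)$. On the range of $U_N$, the operator $U_N(H_N-N\|\nabla\varphi_N\|_2^2)U_N^*$ equals
\begin{multline*}
\frac{p^2}{2M}+\dG\big(q_N(-\Delta+W_x)q_N\big)-\mathsf n\|\nabla\varphi_N\|_2^2+(N-\mathsf n)\av{\varphi_N,W_x\varphi_N}\\
+2\Re\Big(b^*\big(q_N(-\Delta+W_x)\varphi_N\big)\sqrt{N-\mathsf n}\Big).
\end{multline*}
Extend it by zero on the orthogonal complement. We have $q_N\to1$ strongly and $\sqrt N\|\Delta\varphi_N\|_2=O(\ell^{-1/2})$. On any compact set, $\sqrt N\varphi_N=\sqrt\rho$ for large $N$. So these operators converge to $H$ on $\mathcal C_0$. Convergence on a core implies strong resolvent convergence, and hence strong convergence of the unitary groups. The bounded external potential is included by a Dyson series.
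\end{proof}

The statements of Theorems \ref{thm:main} and \ref{thm:drag} about the position of the particle therefore hold for the system (\ref{HN}), if one first lets $N\to\infty$ at fixed density and then $\lambda\to\infty$.

\end{document}
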